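\documentclass{amsart}
\usepackage{amssymb,mathrsfs,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\cz}{\mathbb C}
\newcommand{\rz}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\scrD}{\mathscr D}
\newcommand{\scrR}{\mathscr R}
\newcommand{\eps}{\varepsilon}
\newcommand{\spk}[1]{\langle#1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The homogeneous Kato problem on Lie groups]{The homogeneous Kato square root problem\\ on connected Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study subelliptic operators $H=-\mathrm{div}A\nabla$ with bounded measurable complex coefficients on a connected Lie group. We prove Kato's estimate $\|H^{1/2}u\|\simeq\|\nabla u\|$ without any assumption on the group. It was known for nilpotent groups and in the presence of a spectral gap. The main step is to regard the exponential radical as a boundary and to estimate the associated Green operators in weighted $L_2$-spaces. Applications concern maximal regularity on the half-line and homogeneous Riemannian manifolds.
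\end{abstract}

\maketitle

\section{Introduction}

Kato's square root problem asks whether the square root of an elliptic operator in divergence form is comparable to the gradient. The answer determines the space of initial values in the theory of maximal $L_2$-regularity, and it is a starting point for boundary value problems with rough coefficients. In $\rz^n$ the problem was solved by Auscher, Hofmann, Lacey, McIntosh, Tchamitchian \cite{AHLMT}; see also Axelsson, Keith, McIntosh \cite{AKM}.

Let $G$ be a connected Lie group with right Haar measure $m$. Let $X_1,\dots,X_d$ be linearly independent left-invariant vector fields which generate its Lie algebra. We write $\nabla=(X_1,\dots,X_d)$ and $W^1_2(G)=\{u\in L_2(G)\mid\nabla u\in L_2(G)^d\}$. Let $A\in L_\infty(G,\cz^{d\times d})$ satisfy $\re\spk{A(x)\zeta,\zeta}\ge c|\zeta|^2$ for some $c>0$. We denote by $H$ the maximal accretive operator associated with the form
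$$\mathfrak a(u,v)=\int_G A\nabla u\cdot\overline{\nabla v}\,dm,\qquad u,v\in W^1_2(G).$$

Bandara, ter Elst, McIntosh \cite{BEM} proved that $\scrD(H^{1/2})=W^1_2(G)$ on every such group. This gives an \emph{inhomogeneous} estimate, with $\|u\|$ added on both sides, and says nothing about large scales. For nilpotent groups they also obtained the \emph{homogeneous} estimate $\|H^{1/2}u\|\simeq\|\nabla u\|$. The latter follows from the former if there is a spectral gap, that is, for non-amenable and for compact groups. To our knowledge it has remained open for general groups of polynomial growth and for all amenable groups of exponential growth, even for the $ax+b$ group and for $\mathrm{Sol}$. Our main result covers all cases.

\begin{theorem}\label{thm:main}
For every connected Lie group $G$ and all $X_j$ and $A$ as above there is a constant $C$ such that
$$C^{-1}\|\nabla u\|\le\|H^{1/2}u\|\le C\|\nabla u\|,\qquad u\in W^1_2(G).$$
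\end{theorem}

The usual proof meets two obstacles. First, it uses the bound $\|\nabla^2u\|\le C\|\sum X_j^2u\|$. This bound fails on many groups of polynomial growth (ter Elst, Robinson, Sikora \cite{ERS}) and on the $ax+b$ group (Gaudry, Qian, Sj\"ogren \cite{GQS}). Second, it applies $(1+t^2H)^{-1}\mathrm{div}A$ to constant vectors. For large $t$, the off-diagonal decay of the resolvent is too weak to compensate for exponential volume growth.

Our treatment of the first obstacle resembles, and takes its terminology from, the work of Denk, Seiler \cite{DS} on non-local boundary value problems. There a resolvent is split into an interior operator and a Green operator. Building on Grubb, Kokholm \cite{GK}, the Green operator is estimated only in $L_2$-spaces weighted with powers of the distance to the boundary, where norm bounds and $\scrR$-bounds coincide. The critical estimate then follows by real interpolation between two such weights.

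A group has no boundary, but it may behave as if it had one. On the $ax+b$ group, a partial Fourier transform turns the Laplacian into $-\partial_y^2+\xi^2e^{2y}$, cf.\ Martini \cite{Ma} and Martini, Plewa \cite{MP}. At large scales the potential acts like a Dirichlet condition at $y=-\log|\xi|$. In general, we measure the distance to this boundary by the logarithm of the Laplacian of the exponential radical. Theorem \ref{thm:green} is the corresponding weighted estimate. Interpolation turns it into a square function estimate, and the interior part lives on a nilpotent group. Together they give an analogue of the theorem of Dorronsoro \cite{Do} on affine approximation, which replaces the second order bound. That a fractional gain of regularity can suffice for Kato's problem was observed, for Euclidean domains, by Egert, Haller-Dintelmann, Tolksdorf \cite{EHT}.

For the second obstacle, we replace the principal part of the resolvent by the local distance of a linear function to the domain of $H$. The test functions and the stopping time in Section \ref{sec:5} are adapted from \cite{AHLMT}. In place of dyadic cubes we use a Markov chain built from F\o lner sets. Such sets were used for singular integrals by Hebisch, Steger \cite{HS} and Hebisch \cite{He}; see also Tessera \cite{Te}. Applications are given in Section \ref{sec:6}.

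\section{A short review of square roots and square functions}\label{sec:2}

Norms without index are $L_2$-norms or the corresponding operator norms. The symbols $\lesssim$ and $\simeq$ hide constants which may depend on $G$, the $X_j$ and $A$. Put $R_t=(1+t^2H)^{-1}$. Accretivity gives $\|R_tf\|+t\|\nabla R_tf\|\lesssim\|f\|$. For $u\in W^1_2(G)$ and $e=u-R_tu$ we have $\|e\|^2+t^2\mathfrak a(e,e)=t^2\mathfrak a(u,e)$, whence
\begin{equation}\label{eq:res}
t^{-1}\|(1-R_t)u\|+\|\nabla R_tu\|+t\|HR_tu\|\lesssim\|\nabla u\|.
\end{equation}
We extend $H$ to $\scrD(H)+\cz$ by $H1=0$. Let $v$ belong to this space, and let $0\le\eta\le1$ be a compactly supported Lipschitz function with $|\nabla\eta|\lesssim1/r$. Testing with $\eta^2v$ gives Caccioppoli's inequality
\begin{equation}\label{eq:cacc}
\int\eta^2|\nabla v|^2\,dm\lesssim\int_{\supp\eta}\big(r^{-2}|v|^2+r^2|Hv|^2\big)\,dm.
\end{equation}
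By the quadratic estimates of McIntosh \cite{Mc} for maximal accretive operators,
\begin{equation}\label{eq:mc}
\|H^{1/2}u\|^2\simeq\int_0^\infty t^{-2}\|(1-R_t)u\|^2\,\frac{dt}t,\qquad u\in\scrD(H^{1/2}).
\end{equation}
The next result is taken from \cite{BEM}, after the change of variables $x\mapsto x^{-1}$.

\begin{theorem}\label{thm:BEM}
We have $\scrD(H^{1/2})=W^1_2(G)$ and $\|u\|+\|H^{1/2}u\|\simeq\|u\|+\|\nabla u\|$.
\end{theorem}

\begin{proposition}\label{prop:red}
Let $\Lambda>1$ and $r_k=\Lambda^k$. Assume that
\begin{equation}\label{eq:goal}
\sum_{k\ge0}r_k^{-2}\|(1-R_{r_k})u\|^2\lesssim\|\nabla u\|^2,\qquad u\in W^1_2(G).
\end{equation}
Then $\|H^{1/2}u\|\lesssim\|\nabla u\|$.
\end{proposition}

\begin{proof}
For $r_k\le t\le r_{k+1}$ we have $1-R_t=\big(1+(t^2/r_k^2-1)R_t\big)(1-R_{r_k})$. Thus \eqref{eq:goal} controls the part $t\ge1$ of \eqref{eq:mc}. For $t\le1$ write $u=u_1+u_2$ with $u_2=R_1u$. By Theorem \ref{thm:BEM} and \eqref{eq:res}, the contribution of $u_1$ is at most $C\|H^{1/2}u_1\|^2\lesssim\|\nabla u\|^2$. Moreover, $t^{-1}\|(1-R_t)u_2\|\le t\|Hu_2\|\lesssim t\|\nabla u\|$.
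\end{proof}

The interpolation argument mentioned in the introduction takes the following form.

\begin{lemma}\label{lem:int}
Let $L\ge0$ be self-adjoint in a Hilbert space, $r_k=\Lambda^k$ and $0<\eps\le1$. Assume that
$$\|T_k\|\le C_0,\qquad\|T_ke^{-r_j^2L}\|\le C_0(r_k/r_j)^{1+\eps}\qquad(j\ge k\ge0).$$
Then $\sum_kr_k^{-2}\|T_ku\|^2\le C\|L^{1/2}u\|^2$, where $C$ depends only on $C_0,\eps,\Lambda$.
\end{lemma}

\begin{proof}
The $T_k$ vanish on $\ker L$, so we may assume that $L$ is injective. Write
$$u=(1-e^{-r_k^2L})u+\sum_{j\ge k}e^{-r_j^2L}\big(1-e^{-(r_{j+1}^2-r_j^2)L}\big)u.$$
Since $\|(1-e^{-r^2L})u\|\le r^s\|L^{s/2}u\|$ for $0\le s\le2$, we obtain
$$\sup_kr_k^{-s}\|T_ku\|\le C\|L^{s/2}u\|,\qquad s=1\pm\eps/2.$$
By the spectral theorem, the right-hand sides are weighted $L_2$-norms. Apply the real interpolation functor $(\cdot,\cdot)_{1/2,2}$. On the right it gives $\|L^{1/2}u\|$, and on the left it gives the $\ell_2$-norm with weight $r_k^{-1}$; see Theorems 5.4.1 and 5.6.1 of Bergh, L\"ofstr\"om \cite{BL}.
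\end{proof}

\section{Amenable Lie groups at large scales}\label{sec:3}

In Sections \ref{sec:3} and \ref{sec:4}, and up to Theorem \ref{thm:sf}, the group $G$ is amenable. Equivalently, its quotient by the radical is compact, see Paterson \cite{Pa}. On any group we write $\pi(g)u(x)=u(xg)$. This operator is unitary with respect to right Haar measure. By Chow's theorem, $\|\pi(g)u-u\|\lesssim\|\nabla u\|$, uniformly for $g$ in compact subsets of $G$.

\subsection{A split solvable model}

A simply connected solvable Lie group is called \emph{split} if all operators $\mathrm{ad}\,Y$ have real eigenvalues.

\begin{lemma}\label{lem:model}
There exist a split solvable group $S$ with a left-invariant Riemannian gradient $\nabla_S$, a smooth proper surjection $q:G\to S$, and a linear map $J:W^1_2(G)\to W^1_2(S)$ such that:
\begin{itemize}
\item[(a)] $q$ maps $m$ to a right Haar measure $dx$ of $S$;
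\item[(b)] $|\nabla(\varphi\circ q)|\lesssim|\nabla_S\varphi|\circ q$;
\item[(c)] $\|u-(Ju)\circ q\|+\|\nabla_SJu\|\lesssim\|\nabla u\|$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $N_0$ be the closure of the connected subgroup with Lie algebra $[\mathfrak g,\mathrm{rad}\,\mathfrak g]$. It is nilpotent and normal. Its maximal torus $W$ is normal in $G$, and $N_0/W$ is simply connected. The Lie algebra of $G/N_0$ is the sum of an abelian and a compact semisimple algebra. Hence $G/N_0$ is the product of a vector group and a compact group. The preimage $S_0$ of the vector group in $G/W$ is a simply connected solvable normal subgroup with compact quotient. By Iwasawa \cite{Iw}, $G/W=S_0\rtimes K$ with $K$ compact.

Next we use the real shadow of $S_0$, see Cornulier \cite{Co} and Cowling et al.\ \cite{CKLNO}: there are a torus $T\subset\mathrm{Aut}(S_0)$ and a split solvable closed normal subgroup $S$ of $S_0\rtimes T$ with $S_0\rtimes T=S\rtimes T$. We identify both $S_0$ and $S$ with $(S_0\rtimes T)/T$. An invariant Riemannian metric on this quotient is left-invariant for both groups. In a semidirect product with compact second factor, right Haar measure is the product of the right Haar measures. Therefore the identification also preserves right Haar measures.

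Define $q(x)=s$ if $xW=sk$ with $s\in S_0$ and $k\in K$. Then (a) holds. For $X\in\mathfrak g$, the vector $dq_x(X)$ is the left translate of the $S_0$-component of $\Ad(k)X$. So the image of the unit ball of $\mathfrak g$ under $dq_x$ lies between two balls whose radii do not depend on $x$. This gives (b).

The fibres of $q$ are the left cosets of a compact subgroup $K'\subset G$. Choose a smooth, compactly supported probability measure $\psi$ which is left $K'$-invariant, and put $(Ju)\circ q=\int\pi(g)u\,d\psi(g)$. Then $(Ju)\circ q-u$ and all $X((Ju)\circ q)$, $X\in\mathfrak g$, have the form $\int(\pi(g)u-u)\,d\sigma(g)$ with compactly supported finite measures $\sigma$. This proves (c).
\end{proof}

If $S$ is trivial, then $G$ is compact, $Ju$ is constant, and \eqref{eq:goal} follows at once from (c). So let $S$ be non-trivial. We write $|g|$ for the distance from $g\in S$ to the identity, $B(r)$ for the closed ball of radius $r$ about the identity, and $|F|$ for the right Haar measure of a set $F$. Left translations multiply this measure by constants.

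\subsection{The exponential radical}

Let $\mathfrak n$ be the intersection of the lower central series of the Lie algebra $\mathfrak s$ of $S$. The corresponding subgroup $N$ is closed and normal, and $N$ and $Q=S/N$ are simply connected and nilpotent. Let $|n|_N$ be the intrinsic Riemannian distance from $n\in N$ to the identity. By the theorem of Guivarc'h \cite{Gu} and Osin \cite{Os}, see also \cite{Co},
\begin{equation}\label{eq:dist}
1+|n|\simeq\log(2+|n|_N)\simeq\log(2+|\log n|),\qquad n\in N.
\end{equation}

A Cartan subalgebra of $\mathfrak s$ is nilpotent and maps onto $\mathfrak s/\mathfrak n$. In it we choose unit vectors $Z_1,\dots,Z_a$ whose images form a basis of $\mathfrak s/[\mathfrak s,\mathfrak s]$. Their images in $\mathfrak s/\mathfrak n$ generate this algebra. Put $Z=(Z_1,\dots,Z_a)$, and let $\Phi:S\to\rz^a$ be the homomorphism with $Z_i\Phi_j=\delta_{ij}$. It is Lipschitz and vanishes on $N$. The functions $w\cdot\Phi=\sum w_i\Phi_i$, $w\in\cz^a$, will serve as linear functions.

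The following lemma is known, cf.\ \cite{He,Te}. We include the short proof.

\begin{lemma}\label{lem:folner}
There is a $\kappa\ge1$ such that for each $r\ge1$ some compact set $F\subset B(\kappa r)$ satisfies $0<|FB(4r)|\le\kappa|F|$.
\end{lemma}

\begin{proof}
Give $Q$ the quotient metric, and choose a Borel section $s:Q\to S$ with $|s(y)|\le|y|+1$. In the coordinates $ns(y)$, right Haar measure is $dn\,dy$. Put $F(\rho,r)=\{ns(y)\mid|n|_N\le\rho,\ |y|\le r\}$. If $|y|\le r$ and $|g|\le5r$, then $s(y)g=n's(y')$ with $|y'|\le6r$ and $|n'|\le14r$. By \eqref{eq:dist}, $|n'|_N\le e^{Cr}$. Hence
$$F(e^{Cr},r)B(5r)\subset F(2e^{Cr},6r).$$
Since $N$ and $Q$ are doubling, $F(2e^{Cr},6r)$ and $F(e^{Cr},r)$ have comparable measures. Let $F$ be the closure of $F(e^{Cr},r)$. It lies in a ball of radius $\lesssim r$, again by \eqref{eq:dist}.
\end{proof}

\subsection{Averaging operators}

From now on $\Lambda=\kappa^2(2\kappa+3)^2$ and $r_k=\Lambda^k$. Let $F_k$ be the set of Lemma \ref{lem:folner} for $r=r_k$. Let $\mu_k$ be the probability measure whose density is proportional to
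$$\vartheta_k(x)=\big(1-\dist(x,F_k)/r_k\big)_+.$$
We put
$$\nu_k=\mu_k*\mu_{k-1}*\dots*\mu_0,\qquad E_k=\int\pi(g)\,d\nu_k(g).$$
The measure $\nu_k$ is supported in $B(2(\kappa+1)r_k)\subset B(r_{k+1})$, and therefore also in $F_kB(2r_k)$. For any probability measure $\sigma$, the density of $\mu_k*\sigma$ is at most $1/|F_k|$.

\begin{lemma}\label{lem:aver}
Let $0\le j\le k$, $\delta=r_j/r_k$, and $e,Z_ie\in L_2(S)$. Then, for all $z\in S$,
$$\delta^{-1/2}\|E_kZ_ie\|+\delta^{-1/4}|zF_k|^{1/2}\,|E_kZ_ie(z)|\lesssim r_j^{-1}\|e\|+\|Z_ie\|.$$
\end{lemma}

\begin{proof}
The function $\vartheta_l$ has Lipschitz constant $1/r_l$. Thus, in total variation norm, $\|\mu_l*\delta_h-\mu_l\|\le\kappa|h|/r_l$ for $|h|\le r_l$. Let $|g|\le r_j$ and $\sigma_l=\nu_l*\delta_g-\nu_l$ for $l\ge j$. This measure has total mass zero and is supported in $B((2\kappa+3)r_l)$. Therefore
$$\|\sigma_{l+1}\|=\Big\|\int(\mu_{l+1}*\delta_h-\mu_{l+1})\,d\sigma_l(h)\Big\|\le\Lambda^{-1/2}\|\sigma_l\|,$$
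and $\|\sigma_k\|\le2\delta^{1/2}$. The density of $\sigma_k$ is bounded by $1/|F_k|$. It follows that
$$\|E_k(\pi(g)-1)f\|\le2\delta^{1/2}\|f\|,\qquad|E_k(\pi(g)-1)f(z)|\le2\delta^{1/4}|zF_k|^{-1/2}\|f\|.$$
Now apply $E_k$ to the identity
$$Z_ie=\frac1{r_j}\big(\pi(\exp r_jZ_i)-1\big)e-\frac1{r_j}\int_0^{r_j}\big(\pi(\exp sZ_i)-1\big)Z_ie\,ds.\qedhere$$
\end{proof}

\section{Green operators and approximation by linear functions}\label{sec:4}

Let $L=-\sum Y_j^2$ for an orthonormal basis $(Y_j)$ of $\mathfrak s$. Let $\Delta_N$ be defined in the same way from an orthonormal basis of $\mathfrak n$. Both are non-negative self-adjoint operators in $L_2(S)$. We put
$$\Gamma_\rho=e^\rho\Delta_N(1+e^\rho\Delta_N)^{-1},\qquad\rho\in\rz.$$
Then $0\le\Gamma_\rho\le1$ and $\Gamma_\rho'=\partial_\rho\Gamma_\rho\ge0$. In the example from the introduction, $\Gamma_\rho$ is a smooth cut-off to the region $y\ge-\log|\xi|-\rho/2$. We therefore think of $\Gamma_\rho$ as the restriction to a boundary layer of width $\rho$, and of $\Gamma_\rho e^{-tL}$ as the Green part of the heat semigroup. The point of the following weighted estimate is that the exponent exceeds $1$.

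\begin{theorem}\label{thm:green}
There is an $\eps\in(0,1)$ such that
$$\|\Gamma_\rho e^{-\ell^2L}\|\lesssim(\rho/\ell)^{1+\eps}+e^{-\rho/4},\qquad\rho,\ell\ge1.$$
\end{theorem}

\begin{proof}
Let $u=e^{-\ell^2L}f$ with $\|f\|=1$. This is a smooth vector for $\pi$, with $\|\nabla_Su\|\le\ell^{-1}$ and $\|Lu\|\le\ell^{-2}$. The mass and the energy in the boundary layer are the increasing $C^1$-functions
$$\mathsf m(\rho)=\spk{\Gamma_\rho u,u},\qquad\mathsf e(\rho)=\sum_j\spk{\Gamma_\rho Y_ju,Y_ju}\le\ell^{-2}.$$

\textbf{Step 1.} Choose $b>0$ with $\|\Ad(g)\|^2\le e^{b|g|}$ for all $g\in S$. Since $\mathfrak n$ is an ideal, $\pi(g)^{-1}\Delta_N\pi(g)\le e^{b|g|}\Delta_N$ in the sense of forms. The function $\lambda/(1+\lambda)$ is operator monotone. Using this for $g$ and $g^{-1}$, we get
\begin{equation}\label{eq:mono}
\Gamma_{\rho-b|g|}\le\pi(g)^{-1}\Gamma_\rho\pi(g)\le\Gamma_{\rho+b|g|}.
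\end{equation}

\textbf{Step 2.} Consider the Hermitian form
$$\mathfrak b_j(v,w)=\spk{\Gamma_\rho Y_jv,w}+\spk{\Gamma_\rho v,Y_jw}$$
on smooth vectors. Differentiating \eqref{eq:mono} along $g=\exp(sY_j)$ at $s=0$ gives $|\mathfrak b_j(v,v)|\le b\spk{\Gamma_\rho'v,v}$. Hence $|\mathfrak b_j(v,w)|^2\le b^2\spk{\Gamma_\rho'v,v}\spk{\Gamma_\rho'w,w}$. Since $\sum_j\mathfrak b_j(u,Y_ju)=\mathsf e(\rho)-\spk{\Gamma_\rho u,Lu}$, we obtain
\begin{equation}\label{eq:energy}
\mathsf e(\rho)\lesssim\ell^{-2}\mathsf m(\rho)^{1/2}+\big(\mathsf m'(\rho)\mathsf e'(\rho)\big)^{1/2}.
\end{equation}

\textbf{Step 3.} We show that there is a constant $D\ge2$ with
\begin{equation}\label{eq:poinc}
\mathsf m(2\rho)\lesssim\rho^2\big(\mathsf e(D\rho)+e^{-\rho}\big),\qquad\rho\ge1.
\end{equation}
Integrating along a geodesic and using \eqref{eq:mono}, we find
$$\|\Gamma_\rho^{1/2}(1-\pi(g))u\|\le|g|\,\mathsf e(\rho+b|g|)^{1/2}.$$
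We have $\Gamma_{2\rho}=\EE[1-\pi(\xi)]$, where $\xi$ is Brownian motion on $N$ at an independent exponential time of mean $e^{2\rho}$. By subadditivity, $\EE|\xi|_N\lesssim e^{2\rho}$. So \eqref{eq:dist} gives $\EE\,e^{c|\xi|}\lesssim e^{2\rho}$ for some $c>0$. Thus $\EE[\,|\xi|;\,|\xi|>D_0\rho\,]\lesssim e^{-\rho}$ if $D_0$ is large, and
$$\|\Gamma_\rho^{1/2}\Gamma_{2\rho}u\|\lesssim\rho\,\mathsf e(\rho+bD_0\rho)^{1/2}+e^{-\rho}.$$
By the spectral theorem, $\|\Gamma_\rho^{1/2}(1-\Gamma_{2\rho})u\|\le e^{-\rho/2}$. Adding these two estimates and replacing $\rho$ by $2\rho$ yields \eqref{eq:poinc}.

\textbf{Step 4.} We conclude by the hole-filling argument of Widman \cite{Wi}. Integrate \eqref{eq:energy} over $[\rho,2\rho]$, and use the Cauchy--Schwarz inequality and \eqref{eq:poinc}. This gives
\begin{align*}
\mathsf e(\rho)&\lesssim\big(\mathsf e(D\rho)+e^{-\rho}\big)^{1/2}\Big(\rho\ell^{-2}+\big(\mathsf e(D\rho)-\mathsf e(\rho)\big)^{1/2}\Big),
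\end{align*}
and thus
$$\mathsf e(\rho)\le\tfrac12\big(\mathsf e(D\rho)+e^{-\rho}\big)+C\big(\rho^2\ell^{-4}+\mathsf e(D\rho)-\mathsf e(\rho)\big).$$
With $\theta=(C+\frac12)/(C+1)<1$ we arrive at
$$\mathsf e(\rho)\le\theta\,\mathsf e(D\rho)+\rho^2\ell^{-4}+e^{-\rho}.$$
Choose $\eps\in(0,1)$ with $\theta\le D^{-2\eps}$. Iterating until the argument exceeds $\ell$, we get
$$\mathsf e(\rho)\lesssim(\rho/\ell)^{2\eps}\ell^{-2}+e^{-\rho}.$$
By \eqref{eq:poinc}, $\|\Gamma_\rho u\|^2\le\mathsf m(2\rho)\lesssim(\rho/\ell)^{2+2\eps}+\rho^2e^{-\rho}$.
\end{proof}

\begin{corollary}\label{cor:vert}
For each fixed $C_0\ge1$ and all $U\in W^1_2(S)$,
$$\sum_{k\ge0}r_k^{-2}\sup_{n\in N,\ |n|\le C_0r_k}\|\pi(n)U-U\|^2\lesssim\|\nabla_SU\|^2.$$
\end{corollary}

\begin{proof}
Let $n\in N$, $|n|\le r$ and $1\le r\le\ell$. By \eqref{eq:dist} there is a $D\ge1$ with $|\log n|\lesssim e^{Dr/4}$. Put $\rho=Dr(\ell/r)^\eta$, where $\eta>0$ is defined by $(1-\eta)(1+\eps)=1+\eps/2$. Then
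$$\|(\pi(n)-1)(1-\Gamma_\rho)\|\le|\log n|\,\|\Delta_N^{1/2}(1+e^\rho\Delta_N)^{-1}\|\lesssim e^{-\rho/4}\lesssim(r/\ell)^2.$$
Together with Theorem \ref{thm:green}, this gives $\|(\pi(n)-1)e^{-\ell^2L}\|\lesssim(r/\ell)^{1+\eps/2}$. For $\ell<r$ this bound is trivial. Now apply Lemma \ref{lem:int} to $T_k=\pi(n_k)-1$, with arbitrary $n_k\in N$ such that $|n_k|\le C_0r_k$.
\end{proof}

Corollary \ref{cor:vert} may be seen as a quantitative counterpart of the results of Delorme \cite{De} on reduced cohomology of solvable groups. We now combine it with an estimate for the interior part.

\begin{theorem}\label{thm:dorr}
For all $U\in W^1_2(S)$,
$$\sum_{k\ge0}r_k^{-2}\sup_{|g|\le r_{k+1}}\|\pi(g)U-U-\Phi(g)\cdot E_kZU\|^2\lesssim\|\nabla_SU\|^2.$$
\end{theorem}

\begin{proof}
Let $L_0=-\sum Z_i^2$ and $U_k=e^{-r_k^2L_0}U$. Note that $\|L_0^{1/2}v\|=\|Zv\|$.

\textbf{Step 1.} The $Z_i$ generate a nilpotent Lie algebra. Hence $\pi$ gives a unitary representation of a free nilpotent group, whose generators act as the $Z_i$. The heat kernel of that group is a Schwartz function and is homogeneous under dilations, see Folland, Stein \cite{FS}. Consequently $\|Z_iZ_je^{-tL_0}\|\lesssim1/t$. Lemma \ref{lem:int} now yields
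\begin{equation}\label{eq:inter}
\sum_k\Big(r_k^{-2}\|U-U_k\|^2+r_k^2\sum_{i,j}\|Z_iZ_jU_k\|^2\Big)\lesssim\|ZU\|^2.
\end{equation}

\textbf{Step 2.} Put
$$T_k(g)=\pi(g)U-U-\Phi(g)\cdot ZU_k,\qquad\tau_k=r_k^{-1}\sup_{|g|\le2r_{k+1}}\|T_k(g)\|.$$
Let $|g|\le2r_{k+1}$. On $Q$, the Riemannian distance and the Carnot--Carath\'eodory distance of the images of the $Z_i$ are equivalent at large scales. So there is a path $c:[0,1]\to S$, starting at the identity and with velocity $\sum a_i(s)Z_i$, such that $|a(s)|\lesssim r_k$ and $g=c(1)n$ with $n\in N$. Then $|n|\lesssim r_k$ and $\Phi(g)=\int_0^1a(s)\,ds$. We have
\begin{align*}
T_k(g)={}&\pi(c(1))(\pi(n)-1)U+(\pi(c(1))-1)(U-U_k)\\
&+\sum_i\int_0^1a_i(s)\big(\pi(c(s))-1\big)Z_iU_k\,ds.
\end{align*}
The last term has norm at most $Cr_k^2\max_{i,j}\|Z_jZ_iU_k\|$. By Corollary \ref{cor:vert} and \eqref{eq:inter}, $\sum\tau_k^2\lesssim\|\nabla_SU\|^2$.

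\textbf{Step 3.} It remains to show that $\sum_k\|E_kZU-ZU_k\|^2\lesssim\|\nabla_SU\|^2$. We have
$$\Phi(h)\cdot(\pi(g)-1)ZU_k=T_k(gh)-T_k(g)-\pi(g)T_k(h).$$
Choosing $h=\exp(r_kZ_i)$ and integrating with respect to $d\nu_k(g)$, we see that $\|(E_k-1)ZU_k\|\lesssim\tau_k$.

Next let $U_{-1}=U$, $e_j=U_{j-1}-U_j$, and $d_j=r_j^{-1}\|e_j\|+\|Ze_j\|$ for $j\ge0$. By the spectral theorem, $\sum d_j^2\lesssim\|ZU\|^2$. Lemma \ref{lem:aver} gives
$$\|E_kZ(U-U_k)\|\lesssim\sum_{j\le k}(r_j/r_k)^{1/2}d_j.$$
By Young's inequality, the right-hand side has $\ell_2$-norm at most $C\|ZU\|$.
\end{proof}

\section{Square function estimates for operators in divergence form}\label{sec:5}

We return to the operator $H$ on $G$. For $z\in S$ put $\Omega_k(z)=q^{-1}(zF_kB(2r_k))$. Lemma \ref{lem:model}(a) and the right invariance of $dz$ give
\begin{equation}\label{eq:fub}
\int_S\fint_{\Omega_k(z)}f\,dm\,dz=\int_Gf\,dm,\qquad f\ge0.
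\end{equation}

\subsection{Local distance to the domain}

For $u\in L_{2,\mathrm{loc}}(G)$ define
$$\beta_k(z;u)^2=\inf_{v\in\scrD(H)+\cz}\ \fint_{\Omega_k(z)}\big(r_k^{-2}|u-v|^2+r_k^2|Hv|^2\big)\,dm.$$
This is a seminorm in $u$ which vanishes on constants. The infimum may be taken over a fixed countable set of $v$, and for each $v$ the mean is continuous in $z$. In particular, $\beta_k(\cdot\,;u)$ is measurable.

\begin{lemma}\label{lem:patch}
For $u\in L_2(G)$ we have $r_k^{-2}\|(1-R_{r_k})u\|^2\lesssim\int_S\beta_k(z;u)^2\,dz$.
\end{lemma}

\begin{proof}
We drop the index $k$. Let $\beta^2$ be any number larger than the integral on the right, and put $d\omega(z)=|zF|^{-1}dz$. Choose $v_z\in\scrD(H)+\cz$, countably valued and measurable in $z$, such that $e_z=u-v_z$ and $f_z=Hv_z$ satisfy
\begin{equation}\label{eq:choice}
\int_S\int_{\Omega(z)}\big(r^{-2}|e_z|^2+r^2|f_z|^2\big)\,dm\,d\omega(z)\le\kappa\beta^2.
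\end{equation}
Put $\varphi_z(x)=\vartheta(z^{-1}q(x))\,|F|/\!\int\vartheta$. Then $0\le\varphi_z\le1$ and $|\nabla\varphi_z|\lesssim1/r$. As in \eqref{eq:fub}, almost everywhere on $G$,
$$\int\varphi_z\,d\omega(z)=1,\qquad\int\nabla\varphi_z\,d\omega(z)=0,\qquad\int1_{\Omega(z)}\,d\omega(z)\le\kappa.$$
Choose $0\le\eta_z\le1$, supported in $\Omega(z)$, with $\eta_z=1$ on $\supp\varphi_z$ and $|\nabla\eta_z|\lesssim1/r$.

Let $v=\int\varphi_zv_z\,d\omega(z)$. By \eqref{eq:choice} and \eqref{eq:cacc}, $v\in W^1_2(G)$ and $\|u-v\|\lesssim r\beta$. For $h\in W^1_2(G)$ we use $\mathfrak a(v_z,\varphi_zh)=\spk{f_z,\varphi_zh}$ and obtain
$$\mathfrak a(v,h)=-\Big\langle A\!\int e_z\nabla\varphi_z\,d\omega(z),\nabla h\Big\rangle+\Big\langle\int\varphi_zf_z\,d\omega(z)-g,\ h\Big\rangle,$$
where
$$g=\int A\nabla v_z\cdot\nabla\varphi_z\,d\omega(z)=\iint\varphi_y\,A\nabla(v_z-v_y)\cdot\nabla\varphi_z\,d\omega(y)\,d\omega(z).$$
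Apply the Cauchy--Schwarz inequality, and then \eqref{eq:cacc} to $v_z-v_y=e_y-e_z$ with the cut-off $\eta_y\eta_z$. This gives
\begin{align*}
r^2\|g\|^2&\lesssim\iint\|\eta_y\eta_z\nabla(v_z-v_y)\|^2\,d\omega(y)\,d\omega(z)\\
&\lesssim\iint\int_{\Omega(y)\cap\Omega(z)}\big(r^{-2}|e_z|^2+r^2|f_z|^2\big)\,dm\,d\omega(y)\,d\omega(z)\lesssim\beta^2.
\end{align*}
The other two terms in $\mathfrak a(v,h)$ are estimated directly by \eqref{eq:choice}. Hence
$$|\mathfrak a(v,h)|\lesssim\beta\big(\|\nabla h\|+r^{-1}\|h\|\big).$$
For $f\in L_2(G)$ and $h=R_r^*f$ it follows that $|\spk{(1-R_r)v,f}|=r^2|\mathfrak a(v,h)|\lesssim r\beta\|f\|$. Since $\|(1-R_r)(u-v)\|\lesssim r\beta$, the proof is complete.
\end{proof}

The role of the principal part is played by
$$\gamma_k(z;w)=\beta_k(z;w\cdot\Phi\circ q),\qquad\gamma_k(z)=\sup_{|w|=1}\gamma_k(z;w).$$
Choosing $v$ constant shows that $\gamma_k(z)\lesssim1$. For $u\in W^1_2(G)$ we define the slope $w_k^u=E_kZJu$ and the error
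$$\alpha_k(z;u)^2=r_k^{-2}\fint_{\Omega_k(z)}\big|u-Ju(z)-(\Phi\circ q-\Phi(z))\cdot w_k^u(z)\big|^2\,dm.$$
By the seminorm property,
\begin{equation}\label{eq:pp}
\big|\beta_k(z;u)-\gamma_k(z;w_k^u(z))\big|\le\alpha_k(z;u).
\end{equation}
Since $F_kB(2r_k)\subset B(r_{k+1})$, Theorem \ref{thm:dorr}, Lemma \ref{lem:model}(c) and \eqref{eq:fub} give
\begin{equation}\label{eq:alpha}
\sum_{k\ge0}\int_S\alpha_k(z;u)^2\,dz\lesssim\|\nabla u\|^2.
\end{equation}

\subsection{The Carleson condition}

Let $\xi_k$ be independent random elements of $S$ with laws $\mu_k$. Given $z\in S$ and $l\ge0$, define a Markov chain with decreasing time by
$$z_l=z,\qquad z_{k-1}=z_k\xi_k\quad(k=l,\dots,0).$$
We write $\EE_{z,l}$ for the expectation. For $k<l$, the law of $z_k$ has density at most $1/|zF_l|$. If $f\in L_2(S)$ and $E_{-1}=1$, then $(E_kf)(z_k)$, $k=l,\dots,-1$, is a martingale.

\begin{proposition}\label{prop:carl}
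We have $\displaystyle\sup_{z,l}\ \EE_{z,l}\sum_{k=0}^l\gamma_k(z_k)^2<\infty$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We construct test functions. Fix a unit vector $w\in\cz^a$ and $\delta=\Lambda^{-p}$ with $p\in\mathbb N$. Let $l\ge p$, $z\in S$ and $V=|zF_l|$. Let $0\le\chi\le1$ equal $1$ on $zF_lB(3r_l)$, be supported in $zF_lB(4r_l)$, and have Lipschitz constant $1/r_l$. Put
$$\psi=\chi\,w\cdot(\Phi-\Phi(z)),\qquad b=R_{\delta r_l}(\psi\circ q).$$
Then $\|\nabla_S\psi\|^2\lesssim V$ and $E_lZ\psi(z)=w$. By \eqref{eq:res} and Lemma \ref{lem:model}, with constants independent of $\delta$,
$$\|\nabla b\|+\delta r_l\|Hb\|+\|ZJb\|+(\delta r_l)^{-1}\|Jb-\psi\|\lesssim V^{1/2}.$$
Here we used that $\delta r_l=r_{l-p}\ge1$. Lemma \ref{lem:aver}, applied to $e=Jb-\psi$, gives $|w_l^b(z)-w|\lesssim\delta^{1/4}$. We fix $p$ so large that this difference is at most $1/4$.

The martingale $M_k=(E_kZJb)(z_k)$ then satisfies
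$$\re\spk{M_l,w}\ge\tfrac34,\qquad\EE_{z,l}|M_{-1}|^2\le V^{-1}\|ZJb\|^2\le C_1,$$
where $C_1\ge1$ does not depend on $z,l,w$. Taking $v=b$ in the definition of $\beta_k$, we get $\int_S\beta_k(x;b)^2dx\le r_k^2\|Hb\|^2$. So \eqref{eq:pp} and \eqref{eq:alpha} imply
\begin{equation}\label{eq:test}
\EE_{z,l}\sum_{k=0}^l\gamma_k(z_k;M_k)^2\lesssim1+V^{-1}\big(r_l^2\|Hb\|^2+\|\nabla b\|^2\big)\lesssim1.
\end{equation}

\textbf{Step 2.} Put
$$\mathscr K_w=\{w'\in\cz^a\mid\re\spk{w',w}\ge\tfrac12,\ |w'|\le8C_1\},\qquad\gamma_k^w(x)=\inf_{w'\in\mathscr K_w}\gamma_k(x;w').$$
Let $\tau$ be the largest $k\in\{0,\dots,l\}$ with $M_k\notin\mathscr K_w$, and $\tau=-1$ if there is none. This is a stopping time, and
$$\re\spk{M_\tau,w}\le\frac12+\frac{|M_\tau|^2}{8C_1}+|M_\tau|\,1_{\{\tau=-1\}}.$$
Optional stopping gives $\frac34\le\frac58+(C_1\PP(\tau=-1))^{1/2}$. Hence $\PP(\tau\ge0)\le1-c$ with $c=1/(64C_1)$.

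Fix $l_0$, and let $\mathscr C$ be the supremum of $\EE_{z,l}\sum_{k\le l}\gamma_k^w(z_k)^2$ over $z\in S$ and $l\le l_0$. It is finite, because $\gamma_k^w\lesssim1$. For $l<p$ the expectation is bounded by a constant. For $l\ge p$, we estimate the terms with $k>\tau$ by \eqref{eq:test}, and those with $k\le\tau$ by the Markov property at time $\tau$. This gives $\mathscr C\le C+(1-c)\mathscr C$. So $\mathscr C$ is bounded independently of $l_0$.

\textbf{Step 3.} Let $\mathscr W$ be a finite $(32C_1)^{-1}$-net in the unit sphere of $\cz^a$. Let the seminorm $\gamma_k(x;\cdot)$ attain its maximum on the sphere at $w_0$. By the Hahn--Banach theorem, $\gamma_k(x;w')\ge\gamma_k(x)|\spk{w',w_0}|$ for all $w'$. If $w\in\mathscr W$ is nearest to $w_0$, then $|\spk{w',w_0}|\ge1/4$ for $w'\in\mathscr K_w$. Thus $\gamma_k\le4\max_{w\in\mathscr W}\gamma_k^w$, and Step 2 yields the assertion.
\end{proof}

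\begin{theorem}\label{thm:sf}
If $G$ is amenable, then \eqref{eq:goal} holds.
\end{theorem}

\begin{proof}
Let $f=ZJu$ and $M_k=(E_kf)(z_k)$. For $\lambda>0$, stop the chain at the largest $k\ge0$ with $|M_k|>\lambda$. Proposition \ref{prop:carl} and the Markov property give
$$\EE_{z,l}\sum_{k=0}^l\gamma_k(z_k)^2\,1_{\{|M_k|>\lambda\}}\lesssim\PP\big(\max_k|M_k|>\lambda\big).$$
Integrating against $\lambda\,d\lambda$ and using Doob's inequality, we obtain
$$\EE_{z,l}\sum_{k=0}^l\gamma_k(z_k)^2|M_k|^2\lesssim\EE_{z,l}|f(z_{-1})|^2.$$
Now integrate over $z$. Right Haar measure is invariant under each step of the chain. Letting $l\to\infty$, we find
$$\sum_{k\ge0}\int_S\gamma_k(z)^2|w_k^u(z)|^2\,dz\lesssim\|ZJu\|^2\lesssim\|\nabla u\|^2.$$
Together with \eqref{eq:pp}, \eqref{eq:alpha} and Lemma \ref{lem:patch}, this proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
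If $G$ is amenable, then $\|H^{1/2}u\|\lesssim\|\nabla u\|$ by Theorem \ref{thm:sf} and Proposition \ref{prop:red}. If $G$ is not amenable, its regular representation has no almost invariant vectors \cite{Pa}. Then $\|u\|\lesssim\|\nabla u\|$, and the same inequality follows from Theorem \ref{thm:BEM}.

In both cases the inequality also holds for $H^*$, which has the coefficient matrix $A^*$. For $u\in\scrD(H)$ we get
$$\|\nabla u\|^2\lesssim\re\spk{H^{1/2}u,(H^*)^{1/2}u}\lesssim\|H^{1/2}u\|\,\|\nabla u\|.$$
Since $\scrD(H)$ is a core for $H^{1/2}$, this extends to all of $W^1_2(G)$.
\end{proof}

\section{Maximal regularity and homogeneous manifolds}\label{sec:6}

Theorem \ref{thm:BEM} controls the Cauchy problem for $H$ on bounded time intervals. The homogeneous estimate gives bounds on the whole half-line.

\begin{corollary}
Let $f\in L_2(\rz_+,L_2(G))$ and $u_0\in W^1_2(G)$. The solution of $u'+Hu=f$, $u(0)=u_0$, satisfies
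$$\sup_{t\ge0}\|\nabla u(t)\|+\|u'\|_{L_2(\rz_+,L_2)}+\|Hu\|_{L_2(\rz_+,L_2)}\simeq\|\nabla u_0\|+\|f\|_{L_2(\rz_+,L_2)}.$$
\end{corollary}

\begin{proof}
By \cite{Mc}, $\int_0^\infty\|H^{1/2}e^{-tH}h\|^2dt\lesssim\|h\|^2$, and likewise for $H^*$. The first estimate, with $h=H^{1/2}u_0$, treats the initial value. The second gives by duality
$$\Big\|H^{1/2}\int_0^te^{-(t-s)H}f(s)\,ds\Big\|\lesssim\|f\|_{L_2(\rz_+,L_2)}.$$
Together with the maximal regularity theorem of de Simon \cite{dS}, this proves the upper bound with $H^{1/2}$ in place of $\nabla$. Now apply Theorem \ref{thm:main}. The lower bound is obvious.
\end{proof}

\begin{corollary}
Let $M$ be a connected homogeneous Riemannian manifold. Let $A$ be a bounded, measurable, uniformly accretive endomorphism field of its complexified tangent bundle. Then $H=-\mathrm{div}A\nabla$ satisfies $\|H^{1/2}u\|\simeq\|\nabla u\|$ in $L_2(M)$, taken with respect to the Riemannian measure.
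\end{corollary}

\begin{proof}
Write $M=G/K$, where $G$ is the identity component of the isometry group and $K$ is compact. Choose a left-invariant, right $K$-invariant metric on $G$ for which $G\to M$ is a Riemannian submersion.

If $G$ is unimodular, its Riemannian measure is a right Haar measure. Lift $A$ to the horizontal spaces and extend it by the identity on the vertical ones. The resulting operator on $G$ commutes with the right action of $K$, and it acts as $H$ on invariant functions. So Theorem \ref{thm:main} applies.

Otherwise, some left-invariant vector field $X$ has constant non-zero divergence. Integrating $X|u|^2$ gives $\|u\|\lesssim\|\nabla u\|$ on $G$, and hence on $M$. Bandara, McIntosh \cite{BM} proved the inhomogeneous estimate on complete manifolds with bounded Ricci curvature and positive injectivity radius. It applies to $M$ and to both $H$ and $H^*$. We conclude as in the proof of Theorem \ref{thm:main}.
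\end{proof}

We close by comparing our result with recent work on Riesz transforms. For invariant Laplacians on certain solvable groups of rank one, $L_p$-bounds were obtained in \cite{Ma,MP} and by Liu, Martini \cite{LM}. Chen, Jiang, Li, Li \cite{CJLL} treat the range $1<p<2$ on all complete manifolds. These papers concern self-adjoint operators, for which the case $p=2$ is an identity. For complex or non-symmetric coefficients that case is the content of Theorem \ref{thm:main}. We have not considered its extension to $p\ne2$.

\end{document}
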